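\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\F}{\mathbb F}
\newcommand{\Sg}{\mathfrak S}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Polynomial invariant rings over prime fields]
{Polynomial invariant rings over prime fields and\\
polynomial algebras over the Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
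\subjclass[2020]{Primary 13A50; Secondary 20F55, 55S10}
\keywords{modular invariant theory, pseudoreflection, Nakajima group, Steenrod algebra, unstable polynomial algebra}
\begin{document}
\raggedbottom
\begin{abstract}
We classify the subgroups of $\GL_n(\F_p)$ with a polynomial ring of invariants, for every $n$ and $p$, by an explicit normal form for the group and its basic invariants. As a consequence, we determine all finitely generated polynomial algebras with an unstable action of the Steenrod algebra, with no restriction on the prime or the degrees.
\end{abstract}
\maketitle

\section{Introduction}
In characteristic zero, the finite linear groups with polynomial invariants are the pseudoreflection groups, and Shephard and Todd listed them \cite{Che55,ST54}. In the modular case, generation by pseudoreflections is necessary but not sufficient \cite{Serre68}, and two classification theorems are available. Nakajima found the $p$-groups over $\F_p$ with polynomial invariants \cite{Nak83}, and Kemper and Malle found the irreducible groups \cite{KM97}. Further examples come from gluing representations along a group of transvections \cite{Huang11}, and Braun gave criteria for $p$-groups over larger fields \cite{Braun22}. Recently Chen proved the Kemper--Malle conjecture, which tests polynomiality on pointwise stabilizers, and characterized the $p$-groups with polynomial invariants by the direct summand property \cite{Chen26}. These criteria do not list the groups, and the stabilizer criterion is vacuous when the group fixes a nonzero vector. We give the complete list over prime fields.

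Throughout, $k=\F_p$, $V$ is an $n$-dimensional $k$-vector space, $X=V^*$ and $k[V]=\Sym(X)$. We say \emph{reflection} for pseudoreflection. The building blocks of the classification are the following triples $(K,\Xi,x)$, called \emph{cores}, in which $K\leq\GL(\Xi)$ and $x\in\Xi^K$.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $K$ is irreducible, $\Sym(\Xi)^K$ is polynomial and $x=0$. These groups are listed in \cite{KM97}. The trivial group on a line is the \emph{trivial core}.
\item $K=\Sg_d$, where $p\mid d$ and $d\geq5$. Either $\Xi$ is the permutation module and $x$ is the sum of its basis, or $\Xi$ is the quotient by this sum and $x=0$.
\item $\Xi=kx\oplus U^*\oplus kz$, and $K\cong U\rtimes\Or(q)$ is the group fixing $x$ and $xz-q$. Here $(U,q)$ is an anisotropic quadratic space of dimension two, or of dimension one if $p$ is odd.
\end{enumerate}
Let $m=\dim\Xi/kx$. Every core has homogeneous invariants $f_1,\ldots,f_m$ which together with $x$ generate $\Sym(\Xi)^K$, and whose images generate $\Sym(\Xi/kx)^K$. Their degrees are $2,\ldots,d$ in type (B), and $2,p$ or $2,p+1,p^2$ in type (C).

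Write $X=X_1\oplus\dots\oplus X_r$ and $X_{<i}=\bigoplus_{j<i}X_j$. For each $i$, choose a core $(K_i,\Xi_i,x_i)$, subspaces $C_i\subseteq D_i^-\subseteq X_{<i}$, and an isomorphism
\[
D_i/C_i\cong\Xi_i,\qquad D_i=D_i^-\oplus X_i,
\]
which takes $D_i^-/C_i$ onto $kx_i$. Let $G_i$ be the group of all automorphisms of $X$ which fix $X_j$ pointwise for $j\ne i$, preserve $D_i$, and act on $D_i/C_i$ by an element of $K_i$. Thus $G_i\cong\Hom(X_i,C_i)\rtimes K_i$. We impose one condition:
\begin{equation}\label{eq:cond}
G_1,\ldots,G_{i-1}\text{ preserve $C_i$ and $D_i^-$ and act trivially on }D_i^-/C_i .
\end{equation}
The group generated by $G_1,\ldots,G_r$ is then called \emph{cellular}, and the pairs $(C_i,D_i)$ are its \emph{cells}. For a subspace $C\subseteq X$, the map
\[
\phi_C:X/C\longrightarrow k[V],\qquad \phi_C(z)=\prod_{c\in C}(z+c),
\]
is linear. Let $\theta_{ij}\in k[V]$ be obtained by substituting $\phi_{C_i}|_{\Xi_i}$ into the invariant $f_j$ of the $i$-th core.

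\begin{theorem}\label{thm:main}
Let $G\leq\GL_n(\F_p)$. Then $k[V]^G$ is polynomial if and only if $G$ is cellular. In that case the $\theta_{ij}$ are algebraically independent generators of $k[V]^G$.
\end{theorem}

Nakajima's groups are those with trivial cores, and the groups of Kemper and Malle over $\F_p$ are those with one cell, of type (A). Both results are used in the proof. The restriction to prime fields is essential, since Stong's example shows that Nakajima's normal form already fails over $\F_{p^3}$ \cite[Ch.~8]{CW11}. We do not claim that the cells are unique.

The prime field is also the case needed for Steenrod's problem of describing the polynomial algebras that admit an unstable action of the Steenrod algebra \cite{Steenrod71}. Adams and Wilkerson solved this problem when the degrees are prime to $p$: the algebras are the invariant rings of nonmodular reflection groups \cite{AW80}. Andersen and Grodal determined the degrees of polynomial cohomology rings of spaces \cite{AG08}, but most unstable polynomial algebras are not cohomology rings. We solve the algebraic problem in general. Give $X$ cohomological degree one if $p=2$ and two if $p$ is odd, so that $k[V]$ is an unstable algebra. An \emph{unstable polynomial algebra} is a connected unstable algebra which is polynomial on finitely many generators.

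\begin{theorem}\label{thm:steenrod}
Let $G$ be cellular, and let $a_1,\ldots,a_r$ be powers of $p$ such that $a_j\leq a_i$ whenever $D_i^-$ has nonzero projection to $X_j$. Then the elements $\theta_{ij}^{a_i}$ generate an unstable polynomial subalgebra of $k[V]$. Every unstable polynomial algebra over $\F_p$ is isomorphic to one of these.
\end{theorem}

The \emph{type} of such an algebra is the multiset of degrees of its generators, divided by two if $p$ is odd.

\begin{corollary}\label{cor:types}
A multiset is the type of an unstable polynomial algebra over $\F_p$ if and only if it is a union of multisets $p^eB$, where $e\geq0$ and $B$ is either $\{2,3,\ldots,d\}$ or the multiset of degrees of a core of type \textup{(A)}. For $p=2$, the possibilities for $B$ are
\[
\{2,3,\ldots,d\}\quad(d\geq2),\qquad
\{2^d-2^{d-1},\ldots,2^d-2,2^d-1\}\quad(d\geq1).
\]
\end{corollary}

\section{Cellular groups}\label{sec:cellular}
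For $e\in V$ and $c\in X$, write $1+e\otimes c$ for the map $v\mapsto v+c(v)e$. If it is a reflection, we call $e$ its \emph{root} and $c$ its \emph{form}. For a subspace $S\subseteq V$, let $G_S$ be its pointwise stabilizer. We write $O_p(G)$ for the largest normal $p$-subgroup of $G$, which is the kernel of the action on the composition factors of $V$. We use two theorems repeatedly.
\begin{enumerate}
\item If $k[V]^G$ is polynomial, then every $G_S$, including $G$ itself, has polynomial invariants and is generated by reflections (Serre \cite{Serre68}; see also \cite{Kemper02}).
\item If $G$ is a $p$-group and $k[V]^G$ is polynomial, then $G$ is cellular with trivial cores (Nakajima \cite{Nak83}; see \cite[Ch.~8]{CW11}).
\end{enumerate}
A comparison of fraction fields shows that the degrees of a homogeneous system of parameters in $k[V]^G$ have product at least $|G|$, with equality if and only if the parameters generate $k[V]^G$.

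This criterion gives the invariants of the cores of type (C). They are $xz-q$, the orbit product of $z$ and, if $\dim U=2$, the image of $xz-q$ under the derivation which sends each $\zeta\in\Xi$ to $\zeta^p$. Indeed, in suitable coordinates over $\F_{p^2}$, the form $q$ and its image are $y_1y_2$ and $y_1^{p+1}+y_2^{p+1}$. In type (B) the invariants are elementary symmetric functions.

The following properties of a core are immediate from the list. The group $K$ is generated by reflections, and $O_p(K)$ contains no reflection. If $K\ne1$, then $\Xi/kx$ has a simple nontrivial socle. The submodule $[\Xi,K]$ contains $x$. It equals $\Xi$ for nontrivial cores of type (A), and has codimension one otherwise.

\begin{lemma}\label{lem:suff}
A cellular group $G$ has invariant ring $k[\theta_{ij}]$ and order
\begin{equation}\label{eq:order}
|G|=\prod_i|K_i|\,|C_i|^{m_i},\qquad m_i=\dim\Xi_i/kx_i.
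\end{equation}
Conversely, let $G\leq\GL(V)$ have submodules $C_i\subseteq D_i\subseteq X$ such that $G$ acts on each $D_i/C_i$ as a core, and let $D_i^-$ be the preimage of $kx_i$. Suppose that \eqref{eq:order} holds and that
\begin{equation}\label{eq:tri}
D_i\cap(D_1+\dots+D_{i-1})=D_i^-,\qquad D_1+\dots+D_r=X.
\end{equation}
Then $G$ is cellular with these cells, for any choice of complements $X_i$ to $D_i^-$ in $D_i$.
\end{lemma}
\begin{proof}
By \eqref{eq:cond}, $G_j$ acts trivially on $D_i/C_i$ for $j\ne i$, so the $\theta_{ij}$ are invariant. Modulo $X_{<i}$, they are the $|C_i|$-th powers of a system of parameters of $\Sym(X_i)$. Hence they form a system of parameters of $k[V]$, and the product of their degrees is $\prod_i|G_i|$. The products $g_1\cdots g_r$ with $g_i\in G_i$ are distinct, so this number is at most $|G|$. This proves the first assertion.

For the converse, every $g\in G$ agrees on each $X_i$ with an element of $G_i$. By \eqref{eq:order}, $G$ consists of all linear maps with this property. It therefore contains and is generated by the $G_i$, and \eqref{eq:cond} holds.
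\end{proof}

This proves the sufficiency in Theorem~\ref{thm:main}. For a cellular group, let $V=\bigoplus V_i$ be the decomposition dual to $\bigoplus X_i$. Then $[V,G_i]\subseteq V_i$ and $1+V_i\otimes C_i\subseteq O_p(G)$.

\begin{lemma}\label{lem:cells}
Let $G$ be cellular.
\begin{enumerate}
\item If $1+e\otimes c\in O_p(G)$ and $D_i(e)\ne0$, then $c\in C_i$.
\item Let $\zeta\in X$ be fixed modulo a submodule $C$, and suppose that $\zeta(V_i)\ne0$. Then $C_i\subseteq C$. If $C_i=C$, then $\zeta\notin C$ and the $i$-th core is trivial.
\item The cells can be reordered so that $|C_i|$ is nondecreasing and, for each value of $|C_i|$, the trivial cores come first.
\end{enumerate}
\end{lemma}
\begin{proof}
The element in (i) acts trivially on $\Xi_i$, because $O_p(K_i)$ contains no reflection. For (ii), apply $1+V_i\otimes C_i$ to $\zeta$ to get $C_i\subseteq C$. If equality holds, then $C$ vanishes on $V_i$, so the image of $\zeta$ in $V_i^*=\Xi_i/kx_i$ is a nonzero fixed vector. Finally, (ii) applied to the elements of $D_j^-$, with $C=C_j$, shows that \eqref{eq:tri} holds in the order (iii).
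\end{proof}

\section{Restriction and descent}\label{sec:tools}
Restriction to an invariant hyperplane, which produces an algebra generated by $p$-power powers of linear forms, was used for $p$-groups by Braun \cite{Braun22} and Chen \cite{Chen26}. We need a version in arbitrary codimension.

\begin{lemma}\label{lem:restrict}
Suppose that $k[V]^G$ is polynomial. Let $Z\subseteq X$ be a submodule whose composition factors are trivial, and put $P=G_{Z^\perp}$. Then the image $B$ of $k[V]^P$ in $k[Z^\perp]$ is polynomial and contains a $p$-power power of every linear form. The ring $B^G$ is polynomial and is the image of $k[V]^G$.
\end{lemma}
\begin{proof}
The group $P$ is a normal $p$-subgroup with polynomial invariants. By Nakajima's theorem, $k[V]^P=k[\phi_{C_j}(z_j)]$ for a basis $z_j$ of $X$ and subspaces $C_j\subseteq Z$. Thus $B$ is generated by the restrictions of the $z_j^{|C_j|}$. Selecting a basis from the restrictions of the $z_j$, in order of increasing $|C_j|$, proves the first assertion.

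Let $R'\subseteq B^G$ be the image of $k[V]^G$. Since $k[V]^P$ is free over $k[V]^G$, the $R'$-module $k[V]^P\otimes_{k[V]^G}R'$ is free of rank $[G:P]$. Its quotient $B$ has rank at least $[G:P]$, because $G/P$ acts faithfully on $B$. Hence $B$ is free of this rank over $R'$. It follows that $R'$ is polynomial and has the same fraction field as $B^G$, so $R'=B^G$.
\end{proof}

The next lemma rests on the relation between regular sequences and first cohomology used by Kemper \cite{Kemper99}.

\begin{lemma}\label{lem:descent}
Let $G\leq\GL(V)$ preserve a graded polynomial subalgebra $A\subseteq k[V]$ containing a $p$-power power of every linear form, and suppose that $A^G$ is polynomial. If $\gamma\in H^1(G,A)$ vanishes on $G_H$ for every hyperplane $H$, then $\gamma=0$.
\end{lemma}
\begin{proof}
Extend scalars to $\bar k$ and put $R=A^G$. Outside a subset of codimension two, the stabilizer $G_v$ of a point is trivial or is some $G_H$. For such $v$, choose $b\in A^{G_v}$ equal to $1$ at $v$ and to $0$ on the rest of its orbit. The relative transfer $\operatorname{Tr}_{G_v}^G(b)$ does not vanish at $v$, and it annihilates $\gamma$ by the projection formula.

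Hence, if $\gamma\ne0$, its annihilator contains homogeneous elements $f_1,f_2\in R$ forming a regular sequence on $A$. Let $c$ represent $\gamma$ and write $f_ic=\partial b_i$. The invariant $f_2b_1-f_1b_2$ lies in $(f_1,f_2)A\cap R=(f_1,f_2)R$, since $A$ is free over $R$. After changing the $b_i$ by invariants, we have $f_2b_1=f_1b_2$. Then $b_1=f_1b$ for some $b\in A$, and $c=\partial b$.
\end{proof}

For $p\mid d$, the \emph{heart} of $\Sg_d$ is the space of vectors in $k^d$ with sum zero, modulo the constant vectors. An irreducible group containing a reflection is absolutely irreducible, since its commutant preserves the line of roots of that reflection.

\begin{lemma}\label{lem:H1}
Let $\bar G\leq\GL(U)$ be an irreducible reflection group over $\F_p$. Then $H^1(\bar G,U)$ and $H^1(\bar G,U^*)$ have dimension at most one. Both vanish unless $\bar G$ is one of the following:
\begin{enumerate}
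\item $\Sg_d$ on its heart, with $p\mid d$ and $d\geq5$;
\item $\SL_3(2)$, or $\Sp_{2m}(2)$ with $m\geq3$, on the natural module;
\item $W(E_6)$ in dimension five, with $p=3$.
\end{enumerate}
\end{lemma}
\begin{proof}
A nontrivial normal $p'$-subgroup has no fixed vectors and forces both groups to vanish. This disposes of the imprimitive groups and of the groups containing nontrivial scalars. By the classification of Kantor, Wagner, Zalesski\u\i\ and Sere\v zkin, recalled in \cite{KM97}, the remaining groups over $\F_p$ are symmetric groups on the nontrivial composition factor of the permutation module, reductions of $W(E_6)$, and groups with a normal subgroup $\SL$, $\Sp$ or $\Omega$ acting naturally.

If $p$ is odd and $\bar G$ is generated by $t$ reflections of order two, then counting cocycles gives $\dim H^1\leq t-\dim U$. This treats $\Sg_d$ and $W(E_6)$. The other cohomology groups are known \cite{JP76}, \cite[\S6]{MS12}. For $\Sg_d$ with $p=2$, the dimension is one for even $d\geq6$ and zero for odd $d$. For the classical groups over prime fields, $H^1$ of the natural module is nonzero only for
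\[
\SL_3(2),\quad \Sp_{2m}(2),\quad \Omega_6^+(2),\quad \Omega_3(5),\quad \Omega_4^-(3),\quad \Omega_5(3),
\]
and in the first two cases it has dimension at most one. Restriction to the classical normal subgroup is injective on $H^1$. The last four groups give the scalar-free reflection groups $\Sg_8$, $\Sg_5$, $\Sg_6$ and $W(E_6)$, and $\Sp_4(2)=\Sg_6$.
\end{proof}

In cases (i) and (iii), the invariants of $U$ are not polynomial \cite{KM97}. In case (i), the nonsplit extension of $U$ by a trivial submodule is the space of vectors with sum zero. In case (iii), it is $\Lambda/3\Lambda$, where $\Lambda$ is the root lattice of $E_6$, and its invariants are not polynomial either.

To see this, write $\Lambda=A_2^3+\mathbb Z(\varpi,\varpi,\varpi)$ with $\varpi=\frac13(2,-1,-1)$, and put $\eta=(1,0,-1)$. Consider the vectors $(3\varpi,0,0)$ and $(\eta,\eta,\eta)$. A simultaneous cyclic shift in the three factors fixes both modulo $3\Lambda$. The only reflections on $\Lambda/3\Lambda$ are those in roots, because $W(E_6)$ acts faithfully and orthogonally on $U$. Roots outside $A_2^3$ pair nontrivially modulo $3$ with the first vector, and roots in $A_2^3$ do so with the second. The common stabilizer is thus not generated by reflections, and Serre's theorem applies.

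\section{The classification}\label{sec:classification}
We attach a core to one nontrivial composition factor, show that its kernel has polynomial invariants, and insert the core among the cells of the kernel.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $k[V]^G$ is polynomial. We use induction on $|G|$. By Nakajima's theorem, we may assume that $G$ is not a $p$-group. Choose submodules $Z\subset Y\subseteq X$ such that $Z$ has trivial composition factors and $Y/Z$ is simple and nontrivial. Put
\[
W^+=Z^\perp,\qquad W=Y^\perp,\qquad U=W^+/W,\qquad P=G_{W^+},
\]
and let $\bar G$ be the group induced on $U$. Note that $U^*=Y/Z$.

\medskip
\emph{Step 1. A quotient of $G$.}
Let $\mathcal S$ be the set of reflections in $G$ acting nontrivially on $U$. These are the reflections $1+r\otimes\alpha\in G$ with $r\in W^+\setminus W$ and $\alpha\in Y\setminus Z$. They generate a normal subgroup $N$ which fixes $Z$ and $W$ pointwise and maps onto $\bar G$. Let $E$ be the span of their roots and $D^\circ$ the span of their forms. Define submodules
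\[
C=\{c\in Z:1+E\otimes c\subseteq G\},\qquad
F=\{w\in W:1+w\otimes D^\circ\subseteq G\}.
\]
For $s=1+r\otimes\alpha\in\mathcal S$, $c\in Z$ and $w\in W$, we have
\begin{equation}\label{eq:rigid}
\begin{aligned}
1+r\otimes(\alpha+c)\in G&\iff c\in C,\\
1+(r+w)\otimes\alpha\in G&\iff w\in F.
\end{aligned}
\end{equation}
Indeed, the first element is $(1+r\otimes c)s$. The vectors $e\in W^+$ with $1+e\otimes c\in G$ form an $N$-stable subspace. If it contains $r$, it maps onto $U$, so it is moved by every element of $\mathcal S$ and contains all their roots. The second equivalence is dual.

In particular, $C\subseteq D^\circ$ and $F\subseteq E$. Applying \eqref{eq:rigid} to conjugates of $s$ shows that $G$ has the same kernel $G'$ on $D^\circ/C$ and on $E/F$. Put $K=G/G'$.

Every reflection $t=1+e\otimes c\in G\setminus\mathcal S$ lies in $G'$. For if $\alpha(e)\ne0$ for some $s$ as above, then $c\in D^\circ$, and $c\in Z$ because $t$ acts trivially on $Y/Z$. Then $t^{-1}st=1+r\otimes(\alpha+\alpha(e)c)$, so $c\in C$. It follows that $G=G'N$, and that $P\leq G'$, since $P$ is generated by reflections.

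Choose a complement $V_0$ to $F$ in $E$, and let $L$ be generated by the elements of $\mathcal S$ with root in $V_0$. By \eqref{eq:rigid}, $L$ maps onto $K$. It acts on $V_0\cong E/F$ through $K$ and fixes $V_0^\perp$ pointwise, and $V_0$ is spanned by roots of $L$. Put $\nu=|C|$. The invariants of $1+V_0\otimes C\subseteq P$ are generated by $V_0^\perp$ and $\phi_C(X)$, so they restrict on $V_0$ to $\nu$-th powers. We obtain an $L$-equivariant algebra homomorphism
\[
\res:k[V]^P\longrightarrow k[V_0],\qquad \res(h)=(h|_{V_0})^{1/\nu}.
\]
It factors through the algebra $B$ of Lemma~\ref{lem:restrict}, and $\res\phi_C(y)=y|_{V_0}$ for $y\in D^\circ$.

Let $K_0$ be the kernel of $K\to\bar G$. It embeds as a $\bar G$-submodule in each of
\[
U\otimes\bigl((D^\circ\cap Z)/C\bigr)\quad\text{and}\quad
\bigl((E\cap W)/F\bigr)\otimes U^*.
\]
By absolute irreducibility, $K_0=U\otimes(Z_1/C)=E_1\otimes U^*$ for subspaces $Z_1/C$ and $E_1$ of the same dimension $\rho$. If $\rho>0$, then $U\cong U^*$. The modules $E/F$ and $D^\circ/C$ have no trivial quotient, so
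\begin{equation}\label{eq:dims}
\begin{aligned}
\rho&\leq\dim(E\cap W)/F\leq\rho+\dim H^1(\bar G,U^*),\\
\rho&\leq\dim(D^\circ\cap Z)/C\leq\rho+\dim H^1(\bar G,U).
\end{aligned}
\end{equation}
In Steps 2--4 we prove the following.

\medskip
\emph{Claim.} There is a core $(K,\Xi,x)$ with $[\Xi,K]\cong D^\circ/C$ as $K$-modules and $\dim\Xi/kx=\dim V_0$.

\medskip
\emph{Step 2. Symplectic factors.}
Suppose that $\bar G=\Sp_{2m}(p)$ and $(m,\rho)\ne(1,0)$. Let $I\subseteq Y$ be the preimage of a Lagrangian subspace of $U^*$. The stabilizer $G_{I^\perp}$ is a $p$-group with polynomial invariants. Let $z_j$ and $C_j\subseteq I$ be given by Nakajima's theorem, and let $e_j$ be the dual basis.

Every line in $I/Z$ is spanned by the form of a transvection of $\bar G$. Conjugating by $K_0$, we find at least $p^\rho(p^m-1)/(p-1)$ lines in $D^\circ/C$ spanned by forms $\alpha\in I$ of elements $1+r\otimes\alpha\in\mathcal S$. For each such element, there is a $j$ with $z_j(r)\ne0$ and $e_j\notin W$. By Lemma~\ref{lem:cells}(i), $\alpha\in C_j$, so $1+e_j\otimes\alpha\in\mathcal S$. The root of a symplectic transvection determines its form up to a scalar. Together with \eqref{eq:rigid}, this gives $C_j\subseteq k\alpha+C$. Different lines therefore give different indices $j$.

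For these indices, $z_j$ vanishes on $F$. Otherwise Lemma~\ref{lem:cells}(i) would give $D^\circ\cap I\subseteq C_j$, whereas $(D^\circ\cap I)/C$ has dimension at least two. Hence the chosen $e_j$ are independent in $E/F$. Their images in $U$ are annihilated by $I/Z$, so \eqref{eq:dims} gives
\[
p^\rho\,\frac{p^m-1}{p-1}\leq m+\rho+\dim H^1(\bar G,U^*).
\]
By Lemma~\ref{lem:H1}, the last term is at most one, and is zero if $p$ is odd or $m=1$. Thus $p=2$ and $(m,\rho)$ is $(1,1)$ or $(2,0)$.

\medskip
\emph{Step 3. The case $\rho>0$.}
Let $0\ne\beta\in U^*$ and $0\ne l\in E_1$. Lift $l\otimes\beta\in K_0$ to $N$ and multiply by elements of $1+F\otimes D^\circ$. This yields an element outside $G'$ which fixes the hyperplane $\ker\beta$ of $W^+$ pointwise. By Serre's theorem, the stabilizer of this hyperplane contains an element of $\mathcal S$. So every hyperplane of $U$ is fixed by a reflection of $\bar G$.

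Since $U$ is self-dual, $\bar G$ preserves a nondegenerate form which is alternating, or symmetric with $p$ odd. In the alternating case, $\bar G$ contains every symplectic transvection. Step 2 then gives $\rho=1$ and $\bar G=\SL_2(2)$, the orthogonal group of the anisotropic plane over $\F_2$. In the symmetric case, every vector is a root and so is anisotropic. Hence $\dim U\leq2$ and $\bar G=\Or(q)$ for an anisotropic form $q$. We show that $\rho=1$ in this case as well.

Let $b$ be the polar form of $q$, and write $k[V]^P=k[\phi_{C_j}(z_j)]$ as in Lemma~\ref{lem:restrict}. By that lemma, $q^\nu\in B^G$ lifts to an invariant $h\in k[V]^G$ of degree $2\nu$. If $z_j(E)\ne0$, then $C\subseteq C_j$ by Lemma~\ref{lem:cells}(i). If moreover $C_j\ne C$, the degree of $\phi_{C_j}(z_j)$ exceeds $2\nu$, so this generator does not occur in $h$. Since all $C_j$ vanish on $E$, we obtain, for $v\in C^\perp$, an identity of polynomials in $e\in E$,
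\[
h(v+e)=\bigl(q(e)+\lambda_v(e)+\kappa_v\bigr)^\nu .
\]
Here $\kappa_v\in k$, and $\lambda_v$ is a linear combination of the $z_j$ with $C_j=C$. In particular, $P$ fixes $\lambda_v$ modulo $C$.

Fix $0\ne u\in U$. For $x\in Z_1$, choose $\tau_x\in N$ mapping to $u\otimes x\in K_0$. For $v\in C^\perp$, the vector $\tau_xv-v$ lies in $E$ and has image $x(v)u$ in $U$. On $E$, the map $\tau_x-1$ factors through a map $\mu_x:U\to E\cap W$. Comparing linear terms in $h(\tau_x(v+e))=h(v+e)$ gives
\[
\lambda_v\bigl(\mu_x(u)\bigr)=-x(v)\,b(u,u).
\]
For $x,x'\in Z_1$ and $v'\in C^\perp$, we have
\[
(\tau_x\tau_{x'}-\tau_{x'}\tau_x)v'=x'(v')\mu_x(u)-x(v')\mu_{x'}(u).
\]
The commutator of $\tau_x$ and $\tau_{x'}$ lies in $P$, so $\lambda_v$ annihilates this vector. As $b(u,u)\ne0$, it follows that $x(v)x'(v')=x'(v)x(v')$ for all $v,v'\in C^\perp$. Thus $x$ and $x'$ are dependent modulo $C$, and $\rho=1$.

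In both cases the cohomology groups in \eqref{eq:dims} vanish. Hence $\dim V_0=\dim U+1$, and $D^\circ/C$ is an extension of $U^*$ by a line $kx$. On it, $K$ is the full group of automorphisms fixing $x$ and inducing an isometry of $U^*$. The claim holds with a core of type (C).

\medskip
\emph{Step 4. The case $\rho=0$.}
Now $K=\bar G$. We first show that $k[V_0]^K$ is polynomial. For $\zeta\in(E/F)^*$, consider the cocycle $c_g=g\zeta-\zeta$ of $G/P$, with values in $U^*\subseteq(W^+)^*$.

Its restriction to the stabilizer $\Gamma$ of a hyperplane $\ker\beta$ of $W^+$ is a coboundary in $U^*$. If $\Gamma$ acts trivially on $U$, the restriction is zero. Otherwise $\beta\in U^*$, and $\Gamma$ consists of elements $1+r_g\otimes\beta$ with $r_g\in E$. Let $\mathcal R$ be the span of the $r_g$. The roots of the transvections in $\Gamma$, together with $0$, form an additive group and hence an $\F_p$-subspace. This subspace is $\mathcal R\cap\ker\beta$. So every $w\in\mathcal R\cap W$ is some $r_g$. This $g$ acts trivially on $U$, hence on $E/F$, and so $w\in F$. Therefore $\zeta$ agrees on $\mathcal R$ with some $y\in U^*$, and $c_g=gy-y$ on $\Gamma$.

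The $\nu$-th powers of the elements of $U^*$ lie in $B$, being restrictions of elements of $\phi_C(D^\circ)$. Lemmas~\ref{lem:restrict} and~\ref{lem:descent} give $f\in B$ of degree $\nu$ with $gf-f=c_g^\nu$. Then $\res f-\zeta$ is an $L$-fixed form on $V_0$, so it is zero. Letting $\zeta$ run through a basis modulo $U^*$, we obtain a $K$-module $\Phi\subseteq B$ which $\res$ maps isomorphically onto $V_0^*$. The composite
\[
\Sym(\Phi)^K\longrightarrow B^G\xrightarrow{\ \res\ }k[V_0]^K
\]
is an isomorphism. Thus $k[V_0]^K$ is a graded retract of a polynomial ring, and so is polynomial.

If $\bar G$ is not listed in Lemma~\ref{lem:H1}, then \eqref{eq:dims} gives $V_0\cong U$ and $D^\circ/C\cong U^*$, and we have a core of type (A). The same holds for $\SL_3(2)$. This group is generated by three conjugate transvections, all induced by elements of $\mathcal S$, so $V_0$ is spanned by three roots and $D^\circ/C$ by three forms. Step 2 excludes $\Sp_{2m}(2)$ with $m\geq3$, and the discussion after Lemma~\ref{lem:H1} excludes $W(E_6)$. For $\Sg_d$, the module $V_0$ is not the heart, so $\dim V_0=d-1$. The module $D^\circ/C$ is either the heart or the space of vectors with sum zero. These give the two cores of type (B), and the claim is proved.

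\medskip
\emph{Step 5. The kernel has polynomial invariants.}
We extend $\phi_C:D^\circ/C\to k[V]$ to an equivariant linear map $\psi:\Xi\to k[V]_\nu$. In type (A) there is nothing to do. In types (B) and (C), choose $\zeta\in\Xi\setminus[\Xi,K]$ and consider the cocycle $g\zeta-\zeta\in D^\circ/C$.

Let $H$ be a hyperplane of $V$. Since reflections outside $\mathcal S$ lie in $G'$, the image of $G_H$ in $K$ embeds in the stabilizer of a hyperplane of $U$ in $\bar G$. It therefore has order at most two. Its nontrivial element $s$, if there is one, acts on $\Xi$ as a reflection. For odd $p$ this follows from its eigenvalues. For $p=2$, the group $K$ is $\Sg_d$ with $d\geq4$, and $s$ is a transposition. Hence $(s-1)\Xi=(s-1)(D^\circ/C)$, and the cocycle is a coboundary on $G_H$. Lemma~\ref{lem:descent}, applied to its image under $\phi_C$, provides $\psi(\zeta)$.

The image of $\psi$ is fixed by $G'$. The map $\res\circ\psi$ kills $x$ and is injective on the socle $U^*$ of $\Xi/kx$. By the claim, it induces an isomorphism $\Xi/kx\cong V_0^*$. Let $\theta_1,\ldots,\theta_m\in k[V]^G$ be obtained by substituting $\psi$ into the invariants $f_j$ of the core. The $\res\theta_j$ minimally generate $k[V_0]^K$, which contains $\res(k[V]^G)$. Hence
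\[
k[V]^G=k[\theta_1,\ldots,\theta_m,h_1,\ldots,h_{n-m}]
\]
for suitable homogeneous $h_i$. The invariant $\psi(x)$ has smaller degree than every $\theta_j$, so it is a polynomial in the $h_i$. Let $\xi_1,\ldots,\xi_m$ be the images under $\psi$ of a basis of $\Xi$ modulo $kx$. Then $k[V]^G\subseteq k[\xi,h]\subseteq k[V]^{G'}$, and the product of the degrees of the $\xi_j$ and $h_i$ is $|G|/|K|=|G'|$. Therefore $k[V]^{G'}=k[\xi,h]$.

\medskip
\emph{Step 6. Inserting the cell.}
By induction, $G'$ is cellular. From now on, $(C_j,D_j)$ denote its cells, ordered as in Lemma~\ref{lem:cells}(iii), and we write $X_j=kz_j$ for the trivial cores. Since $1+V_0\otimes C\subseteq O_p(G')$, Lemma~\ref{lem:cells}(i) gives
\begin{equation}\label{eq:contain}
D_j(V_0)\ne0\ \Longrightarrow\ C\subseteq C_j.
\end{equation}
Let $J$ be the set of indices with trivial core and $C_j=C$.

We first construct a submodule $D\supseteq D^\circ$ with $D/C\cong\Xi$. In type (A), take $D=D^\circ$. Otherwise choose $0\ne l\in V_0\cap W$. Some element of $\psi(\Xi)$ is nonzero at $l$, and hence so is one of the generators of $k[V]^{G'}$ of degree at most $\nu$ given by Lemma~\ref{lem:suff}. By \eqref{eq:contain}, this generator is $\phi_C(z)$ with $z=z_j$ and $j\in J$. Put $D=D^\circ\oplus kz$. It is stable under $G=G'L$, and $G'$ acts trivially on $D/C$.

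Choose $\zeta\in\Xi$ with $\res\psi(\zeta)=z|_{V_0}$. For a generating reflection $s$ of $L$ with form $\alpha$, both $sz-z$ and $s\zeta-\zeta$ are multiples of $\alpha$ in $D^\circ/C$. They have the same restriction to $V_0$, so they are equal. Thus $D/C\cong\Xi$. In all types, $D^-=D\cap V_0^\perp$. Choose a complement $X_0$ to $D^-$ in $D$, and let $\pi:X\to X_0$ be the projection with kernel $V_0^\perp$.

Next we make the cells of $G'$ stable under $G$. The space $D_j^\circ=C_j+[D_j,G']$ is spanned by the forms of reflections $s'=1+r'\otimes\alpha'\in G'$ with $r'\in V_j$. Let $s=1+r\otimes\alpha\in\mathcal S$, and suppose that $\alpha'(r)\ne0$ for such an $s'$. On each composition factor of $V$, one of $s$ and $s'$ acts trivially. Hence $(s-1)(s'-1)$ is nilpotent, and taking its trace gives $\alpha(r')=0$. The commutator $s'^{-1}s^{-1}s's$ is then a transvection with root $r'$ and form $\alpha$, and it lies in $O_p(G')$. By Lemma~\ref{lem:cells}(i), $\alpha\in C_j$. Consequently $L$ preserves $C_j$ and $D_j^\circ$ and acts trivially on $D_j^\circ/C_j$.

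If $D_j=D_j^\circ$, put $D_j'=D_j$. Otherwise write $D_j=D_j^\circ\oplus kz_j$ and put
\[
D_j'=D_j^\circ+kz_j',\qquad z_j'=z_j-\pi z_j.
\]
The form $z_j'$ is fixed by $L$. By \eqref{eq:contain}, $\pi z_j$ is fixed by $G'$ modulo $C_j$. Hence, provided that $z_j'\notin D_j^\circ$, the group $G$ acts on $D_j'/C_j$ as the $j$-th core of $G'$.

It remains to select and order the cells. Let $Z'$ be the sum of the $D_j$ with $|C_j|<\nu$. It vanishes on $V_0$ by \eqref{eq:contain}, so these cells are unchanged and $X_0\cap Z'=0$. By Lemma~\ref{lem:cells}(ii), $D\subseteq Z'\oplus\bigoplus_{j\in J}kz_j$. The exchange lemma gives a subset $J_0\subseteq J$ with $m$ elements such that
\[
Z'\oplus\bigoplus_{j\in J}kz_j=Z'\oplus X_0\oplus\bigoplus_{j\in J\setminus J_0}kz_j'.
\]
Delete the cells indexed by $J_0$ and replace every other $D_j$ by $D_j'$. Insert $(C,D)$ after the trivial cores with $|C_j|=\nu$.

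Each of those trivial cores has $C_j\subseteq Z'$. Since $\pi D^-=0$, the space $D^-$ lies in the sum of $Z'$ and the $kz_j'$ with $j\in J\setminus J_0$. From the inserted cell onwards, the partial sums of the cells contain $X_0$ and agree with the old partial sums. So $z_j'\notin D_j^\circ$ for every retained cell, and \eqref{eq:tri} holds. The right side of \eqref{eq:order} has been multiplied by $|K|=[G:G']$. By Lemma~\ref{lem:suff}, $G$ is cellular.
\end{proof}

The classification of irreducible reflection groups entered only through Lemma~\ref{lem:H1} and the discussion following it. The primality of the field was used both through Nakajima's theorem and at the beginning of Step 4.

\section{Polynomial algebras over the Steenrod algebra}\label{sec:steenrod}
We use Wilkerson's extension \cite{Wil02} of the Adams--Wilkerson theorem. It states that every finitely generated connected unstable algebra which is an integrally closed domain is isomorphic to $A^G$, where
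\[
A=k[y_1^{p^{e_1}},\ldots,y_n^{p^{e_n}}]\subseteq k[V]
\]
for a basis $y_i$ of $X$, and $G\leq\GL(V)$ preserves $A$. We remove the exponents by adding variables.

Let $X^{(e)}$ be the span of the $y_i$ with $e_i\leq e$. These subspaces are $G$-stable. Let $T$ be a space of new variables $t_1,\ldots,t_s$, where $s=\max e_i$, and let $T_e$ be the span of the first $e$ of them. Put $\hat V=(X\oplus T)^*$. Let $M$ be the group of maps which fix $T$ pointwise and send $\zeta\in X$ to $\zeta+\mu(\zeta)$, where $\mu\in\Hom(X,T)$ satisfies $\mu(X^{(e)})\subseteq T_e$ for $0\leq e\leq s$. Then $G$ normalizes $M$, and
\[
\hat A=k[\hat V]^M=k[t_1,\ldots,t_s]\bigl[\phi_{T_{e_i}}(y_i)\bigr],\qquad \hat A/T\hat A=A.
\]

\begin{lemma}\label{lem:lift}
If $A^G$ is polynomial, then $\hat A^G$ is polynomial and $\hat A^G/T\hat A^G=A^G$.
\end{lemma}
\begin{proof}
We first show that $\hat A^{G_H}\to A^{G_H}$ is surjective for every hyperplane $H=\ker\alpha$. The group $G_H$ is the semidirect product of its group of transvections and a cyclic group $\langle\sigma\rangle$ of order $d$ prime to $p$. Choose a basis of $X$ consisting of $\alpha$ and $\sigma$-fixed forms, adapted both to the $X^{(e)}$ and to the subspace fixed by the transvections. Then $A^{G_H}$ has one generator for each basis element. If that element first appears in $X^{(e)}$, the generator is
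\[
\alpha^{dp^e},\qquad z^{p^e},\qquad\text{or}\qquad \phi_{k\alpha}(z)^{p^e},
\]
according as the element is $\alpha$, another form $z$ fixed by the transvections, or a form $z$ moved by them. In the last case $\alpha\in X^{(e)}$. These generators lift to $\phi_{T_e}(\alpha)^d$, $\phi_{T_e}(z)$ and $\phi_{T_e+k\alpha}(z)$.

Now put $\hat R=\hat A^G$, and lift a homogeneous basis of $A$ over $A^G$ to homogeneous elements $b_i\in\hat A$. The determinant $\det(gb_i)_{g,i}$ is nonzero modulo $T$, so the $b_i$ span a free $\hat R$-submodule of full rank. As $\hat R$ is normal, the support of the quotient is empty or a cone of pure codimension one.

In the latter case the support meets the $n$-dimensional locus $T=0$ in dimension at least $n-1$. It then contains the image of a point $v\in V\otimes\bar k$ whose stabilizer is trivial or some $G_H$. The inclusions $\hat R\subseteq\hat A^{G_v}$ and $A^G\subseteq A^{G_v}$ are \'etale at $v$, and $\hat A^{G_v}\to A^{G_v}$ is surjective. Hence the two quotient maps by $G$ have the same scheme-theoretic fibre through $v$. The $b_i$ span the coordinate ring of this fibre, contrary to Nakayama's lemma.

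Thus $\hat A$ is free over $\hat R$, and $\hat R$ is polynomial. The ring $A$ is free on the same basis over $\hat R/T\hat R\subseteq A^G$, so these two rings coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steenrod}]
Given $G$ and the $a_i$, let $A$ be generated by the $a_i$-th powers of the elements of $X_i$, for all $i$. It is closed under the Steenrod operations. The condition on the $a_i$ says that $A$ contains the $a_i$-th powers of the elements of $D_i$. Hence $A$ is $G$-stable and contains the $\theta_{ij}^{a_i}$. It has rank $|G|$ over the polynomial ring they generate, which is therefore $A^G$.

Conversely, write an unstable polynomial algebra as $A^G$. By Lemma~\ref{lem:lift} and Theorem~\ref{thm:main}, the group $M\rtimes G$ is cellular on $\hat V$. Its trivial cores with $C_i=0$ span the space of invariant linear forms, and any basis of that space can be used for them. We may thus assume that the first $s$ cells are $(0,kt_e)$, for $1\leq e\leq s$.

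For the other cells, let $\bar C_i$ and $\bar D_i$ be their images in $X$, and put $a_i=|C_i\cap T|$. Then
\[
\phi_{C_i}(z)\equiv\phi_{\bar C_i}(\bar z)^{a_i}\pmod T.
\]
The pairs $(\bar C_i,\bar D_i)$ are the cells of a cellular group on $V$, with one adjustment when $x_i$ becomes zero. In that event a core of type (B) becomes the second core of that type. A core of type (C) splits into two cells of type (A), namely $\Or(q)$ on $U^*$, followed by the trivial core for $z$ with $\bar C_i$ enlarged by $U^*$. These two cells have the same generators as the original cell modulo $T$, and we give both the exponent $a_i$.

By Lemma~\ref{lem:lift}, $A^G$ is generated by the elements $\theta_{ij}^{a_i}$ of this cellular group. If $D_i^-$ has nonzero projection to $X_j$, then $C_j\subseteq C_i$ by Lemma~\ref{lem:cells}(ii), so $a_j\leq a_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:types}]
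By Theorem~\ref{thm:steenrod}, a type is a union of $p$-power multiples of degree sets of cores. The degree sets of type (C) are unions of $p$-power multiples of those of the trivial core and of $\Or(q)$. Conversely, every $B$ in the statement is the type of an invariant ring, with $\{2,\ldots,d\}$ given by $\Sg_d$ on the vectors with sum zero. Frobenius powers and tensor products of these rings give all the required unions.

For $p=2$, the irreducible groups with polynomial invariants are $\GL_d(2)$ and the groups $\Sg_d$, with $d$ odd, on the vectors with sum zero \cite{KM97}. The degrees of $\GL_d(2)$ are those of the Dickson invariants.
\end{proof}

\end{document}
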